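\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}

\title{H\"older Continuity and Optimal Exponents via Excess Decay for Stochastic Porous Medium Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that solutions of the stochastic porous medium equation with exponent $m>1$ are almost surely locally H\"older continuous, in every dimension and with no sign condition. The noise may be additive or nonlinear multiplicative, and it may be rough in space. For space-time white noise in one dimension we obtain every exponent below $\frac1{m+1}$ in space and below $\frac1{m+3}$ in time. When this noise is additive, neither threshold can be exceeded near any zero of the solution. The proof compares the solution on every small cylinder with a solution of the deterministic equation, and then iterates an excess decay estimate along intrinsic cylinders.
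\end{abstract}

\section{Introduction}\label{section1}

The subject of this paper is the stochastic porous medium equation
\begin{equation}\label{eq}
\mathrm du=\big(\Delta\phi(u)+f\big)\dd t+\sum_{k\ge1}g_k\dd W^k\quad\text{in }\Omega_T,\qquad \phi(u)=|u|^{m-1}u .
\end{equation}
Here $m>1$, $\Omega_T=(0,T)\times\Omega$, and $\Omega\subset\R^d$ is a bounded open set with $d\ge1$. The $W^k$ are independent Brownian motions with respect to a filtration satisfying the usual conditions. We write
\[
p=m+1,\qquad p'=p/m,\qquad V(u)=|u|^{\frac{m-1}2}u .
\]
The coefficients $f$ and $g_k$ may depend on $u$ in any progressively measurable way, and only their size is restricted. We assume that there are $\theta\in(0,1]$ and a finite random variable $K\ge0$ such that, almost surely and for a.e.\ $t$,
\begin{equation}\label{hyp}
|f|\le K(1+|u|^m),\qquad \sum_{k}\|g_k(t)\|_{H^{-1}(B)}^2\le Kr^{2\theta}\int_{B}\big(1+|u(t,x)|^{p}\big)\dd x
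\end{equation}
for every ball $B\subset\Omega$ of radius $r\le1$. The norm of $H^{-1}(B)$ is the one dual to $\|D\eta\|_{L^2(B)}$ on $H^1_0(B)$.

There are three prototypes. In the last two, $\sigma$ is any progressively measurable field with $\sigma^2\le C(1+|u|^p)$, and $G_B$ is the Green function of $B$.
\begin{itemize}
\item[(a)] Function-valued noise with $\sum_kg_k^2\le C(1+|u|^p)$. Poincar\'e's inequality gives $\theta=1$.
\item[(b)] The product of $\sigma$ and space-time white noise in $d=1$. The sum in \eqref{hyp} equals $\int_BG_B(x,x)\sigma^2\dd x$, so $\theta=\frac12$.
\item[(c)] The product of $\sigma$ and a noise that is white in time with spatial covariance $|x-y|^{-b}$, where $0<b<\min\{2,d\}$. The sum equals $\iint G_B(x,y)|x-y|^{-b}\sigma(x)\sigma(y)\dd x\dd y$, and Schur's test gives $\theta=1-\frac b2$.
\end{itemize}
Such equations describe filtration with random sources, crowded populations and growing interfaces. For their existence theory we refer to \cite{BDR,DGG19,DGG21,KR}.

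For the stochastic heat equation, regularity can be read off from the convolution of the noise with the heat kernel. In the cases above one finds H\"older continuity of every order below $\theta$ in space and below $\theta/2$ in time \cite{SS,Wal}. No such formula is available for \eqref{eq}, and the question is whether the paths are still continuous.

For uniformly parabolic equations the answer is known. H\"older estimates for function-valued noise were proved by Debussche, de Moor and Hofmanov\'a \cite{DMH} and by Hsu, Wang and Wang \cite{HWW}. Otto and Weber \cite{OW} treated additive space-time white noise in one dimension, with $\phi'$ bounded above and away from zero. They combined the $H^{-1}$ contraction with a Campanato iteration based on the De Giorgi--Nash theorem, and theirs is the earlier work closest to our method.

In the degenerate case, H\"older continuity without noise goes back to Caffarelli and Friedman \cite{CF} and to DiBenedetto and Friedman \cite{DF}. With noise, Gess \cite{Ge} proved continuity for spatially smooth \emph{linear} multiplicative noise, which can be removed by a change of unknown. For nonlinear noise there are the supremum bounds of Dareiotis and Gess \cite{DG} and the optimal Sobolev estimates of Bruno, Gess and Weber \cite{BGW}. For white noise, Dareiotis, Gerencs\'er and Gess \cite{DGG21} constructed solutions with fractional Sobolev regularity. Tempelmayr and Weber \cite{TW} obtained $L^1$-based bounds in a singular regime. These results do not give continuous paths for nonlinear or white noise, and to our knowledge that problem has remained open.

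We solve it with the scheme that Ma, Xiong and Zhang \cite{MXZ}, following Duzaar and Mingione \cite{DM}, used for mixed local and nonlocal parabolic equations with a measure $\mu$ as datum. On each cylinder $Q$ they compare $u$ with a solution $v$ of the homogeneous equation, and prove a bound of the form
\[
\sup_t\int_B|u-v|\dd x\le 2|\mu|(Q).
\]
The H\"older estimate for $v$ then yields an excess decay estimate for $u$, which is summed over the scales. The datum enters only through its size on $Q$. A noise has infinite total variation, but we show that its quadratic variation in $H^{-1}(B)$ can take over the role of $|\mu|(Q)$. We begin with the notion of solution, which involves no derivatives of $u$ and no boundary conditions.

\begin{definition}\label{defsol}
Let $u$ and $f$ be progressively measurable, with paths in $L^p(\Omega_T)$ and $L^{p'}(\Omega_T)$ respectively. Let $g_k$ be progressively measurable with values in $H^{-1}(\Omega)$, with $\sum_k\int_0^T\|g_k\|_{H^{-1}(\Omega)}^2\dd t<\infty$ almost surely. We call $u$ a solution of \eqref{eq} if, for each $\eta\in C_c^\infty(\Omega_T)$, almost surely
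\begin{equation}\label{weak}
-\int_{\Omega_T}\big(u\,\partial_t\eta+\phi(u)\Delta\eta+f\eta\big)\dd x\dd t=\sum_k\int_0^T\langle g_k(t),\eta(t)\rangle\dd W^k .
\end{equation}
\end{definition}

For $z_0=(t_0,x_0)$ and $r,\lambda>0$ we use the intrinsic cylinders
\[
Q_r^\lambda(z_0)=(t_0-\lambda^{1-m}r^2,\,t_0+\lambda^{1-m}r^2)\times B_r(x_0).
\]
We omit $z_0$ if it is the origin, and $\lambda$ if it equals $1$. A solution of the homogeneous equation
\begin{equation}\label{hom}
\partial_tv=\Delta\phi(v)
\end{equation}
in a cylinder $Q$ always means a function $v\in L^p(Q)$ that satisfies \eqref{hom} in the sense of distributions.

\begin{definition}\label{defadm}
For $0<\alpha\le1$ put $\beta(\alpha)=\frac{\alpha}{2-\alpha(m-1)}$ whenever the denominator is positive. An exponent $\alpha\in(0,\frac1m)$ is admissible if there is $C$ such that every solution of \eqref{hom} in $Q_1$ with $|v|\le1$ satisfies
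\begin{equation}\label{adm}
|v(t,x)-v(t',x')|\le C\big(|x-x'|^\alpha+|t-t'|^{\beta(\alpha)}\big)\quad\text{in }Q_{1/4}.
\end{equation}
We denote by $\alpha_0=\alpha_0(d,m)$ the supremum of the admissible exponents.
\end{definition}

Every exponent below $\alpha_0$ is admissible, and $\alpha_0>0$ by Theorem \ref{thmhom} below. Our main result is the following.

\begin{theorem}\label{thmmain}
Let $u$ be a solution of \eqref{eq} satisfying \eqref{hyp}. There is a random variable $Z\ge0$ with $\mathbb Ee^Z\le C(d,\Omega_T)$ such that the following holds almost surely, with
\[
S=2+K+Z+\|u\|_{L^p(\Omega_T)}.
\]
The function $u$ has a continuous representative in $\Omega_T$. If $\mathcal K\subset\Omega_T$ is compact and $0<\gamma<\min\{\theta,\frac{p}{2}\alpha_0\}$, then $|u|\le CS^n$ on $\mathcal K$, and
\begin{equation}\label{main1}
|V(u(z))-V(u(z'))|\le CS^n\Big(|x-x'|^2+\max\{|u(z)|,|u(z')|\}^{m-1}|t-t'|\Big)^{\gamma/2}
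\end{equation}
for all $z=(t,x)$ and $z'=(t',x')$ in $\mathcal K$. In particular, with $\alpha=2\gamma/p$,
\begin{equation}\label{main2}
|u(z)-u(z')|\le CS^n\big(|x-x'|^{\alpha}+|t-t'|^{\beta(\alpha)}\big).
\end{equation}
Here $n=n(d,m,\theta)$ and $C=C(d,m,\theta,\gamma,\mathcal K,\Omega_T)$ are deterministic.
\end{theorem}

Boundedness of $u$ is part of the conclusion. If $K$ and $\|u\|_{L^p(\Omega_T)}$ have moments of all orders, then so do the local H\"older norms.

The proof has two ingredients. One is the comparison estimate of Lemma \ref{lemcomp}, which holds on all cylinders outside a single null set. The other is the next theorem. It is essentially classical, but we need it for distributional solutions that change sign, so we derive it from the known estimate for weak solutions.

\begin{theorem}\label{thmhom}
Solutions of \eqref{hom} are locally bounded and continuous, and $\alpha_0>0$. If $d=1$, then $\alpha_0=\frac1m$.
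\end{theorem}

Since $\frac{p}{2m}>\frac12$, the two theorems give explicit exponents for white noise.

\begin{corollary}\label{corwhite}
Let $d=1$, let the noise be as in {\rm(b)}, and let $|f|\le K(1+|u|^m)$. Almost surely, $u$ is locally H\"older continuous of every order below $\frac1{m+1}$ in space and below $\frac1{m+3}$ in time. The function $V(u)$ is locally H\"older continuous of every order below $\frac12$ in space.
\end{corollary}

These two exponents are the ones suggested by scaling, and they appear in the physics literature \cite{BFLR}. Our last result shows that they are optimal.

\begin{theorem}\label{thmopt}
Let $f=0$, and let the noise be as in {\rm(b)} or {\rm(c)} with $\sigma\equiv1$. Assume $\theta\le\frac p2\alpha_0$, which always holds in case {\rm(b)}. Put $\alpha_*=2\theta/p$ and $\beta_*=\beta(\alpha_*)$. Almost surely, for every $z_0\in\Omega_T$ with $u(z_0)=0$, every $\alpha_1>\alpha_*$ and every $\beta_1>\beta_*$, neither of the bounds
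\begin{equation}\label{toogood}
|u(t,x)-u(t,x')|\le C|x-x'|^{\alpha_1},\qquad |u(t,x)-u(t',x)|\le C|t-t'|^{\beta_1}
\end{equation}
holds in a neighbourhood of $z_0$.
\end{theorem}

\begin{remark}
Zeros do occur. If $\Omega$ is connected and $u$ attains weakly an initial datum that changes sign, then $u(t,\cdot)$ changes sign for small $t$, and so it vanishes somewhere. Our estimates are interior ones, and we do not determine $\alpha_0$ for $d\ge2$. We do not treat $m<1$, nor gradient noise, which corresponds to $\theta=0$.
\end{remark}

Section \ref{section2} gathers known results and an exponential inequality. Section \ref{section3} deals with the homogeneous equation and proves Theorem \ref{thmhom}. The comparison and excess decay estimates are in Section \ref{section4}. Theorems \ref{thmmain} and \ref{thmopt} are proved in Section \ref{section5}.

\section{Preliminaries}\label{section2}

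The letters $c$ and $C$ denote positive deterministic constants that may change from line to line.

\subsection{Auxiliary results}

We use the elementary inequalities
\begin{equation}\label{alg}
\begin{gathered}
(\phi(a)-\phi(b))(a-b)\ge c\,|V(a)-V(b)|^2,\\
|V(a)-V(b)|\ge c\max\{|a|,|b|\}^{\frac{m-1}2}|a-b|\ge c\,|a-b|^{p/2}.
\end{gathered}
\end{equation}
If $v$ solves \eqref{hom} in $Q_r^\lambda(z_0)$, then
\begin{equation}\label{scal}
\lambda^{-1}v(t_0+\lambda^{1-m}r^2t,\,x_0+rx)
\end{equation}
solves \eqref{hom} in $Q_1$. We measure size and excess by
\[
E(h;Q)=\Big(\fint_Qh^2\dd x\dd t\Big)^{1/2}.
\]
Thus $E(V(u);Q)^2=\fint_Q|u|^p$, and $E(h;Q')\le(|Q|/|Q'|)^{1/2}E(h;Q)$ whenever $Q'\subset Q$.

\begin{lemma}\label{lemiter}{\rm(\cite[Chapter I, Lemma 4.1]{DiB})}
Let $Y_j\ge0$ satisfy $Y_{j+1}\le Ab^jY_j^{1+\kappa}$, where $A,\kappa>0$ and $b>1$. If $Y_0\le A^{-1/\kappa}b^{-1/\kappa^2}$, then $Y_j\to0$.
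\end{lemma}

\begin{lemma}\label{lemDF}{\rm(\cite{DF}, and \cite{Liao} for solutions of either sign)}
There are $\kappa\in(0,1)$ and $C$, depending only on $d$ and $m$, with the following property. If $v$ solves \eqref{hom} in $Q_1$, $|v|\le1$ and $DV(v)\in L^2_{\rm loc}(Q_1)$, then
\[
|v(t,x)-v(t',x')|\le C\big(|x-x'|+|t-t'|^{1/2}\big)^{\kappa}\quad\text{in }Q_{1/2}.
\]
\end{lemma}

Such a $v$ also has $D\phi(v)\in L^2_{\rm loc}$. By the usual chain rule it is continuous in time with values in $L^2_{\rm loc}$, so it is a weak solution in the sense of those papers.

\begin{lemma}\label{lemSch}{\rm(Schauder estimate, \cite[Chapter IV]{Lie})}
Let $y$ be a weak solution of $\partial_ty=\operatorname{div}(aDy)$ in $Q_1$, where $a\ge L^{-1}$ and $\|a\|_{C^\kappa(Q_1)}\le L$. Then
\[
|y(t,x)-y(0,0)|\le C(d,L,\kappa)\big(|x|+|t|^{1/2}\big)\|y\|_{L^2(Q_1)}\quad\text{in }Q_{1/4}.
\]
\end{lemma}

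\subsection{Energy inequalities in $H^{-1}$}

Let $B$ be a ball of radius $r$, and let $G=(-\Delta)^{-1}$ with zero boundary values on $B$. The operator $G$ maps $L^p(B)$ boundedly into $W^{2,p}(B)$, and $\|Gy\|_{L^p}\le r^2\|y\|_{L^p}$. We use the Gelfand triple
\[
X=L^p(B)\subset H=H^{-1}(B)\subset X^*,\qquad (y,y')_H=\langle y,Gy'\rangle .
\]
For $\psi\in L^{p'}(B)$, the elements $\psi$ and $\Delta\psi$ of $X^*$ act by $y\mapsto\int_B\psi\,Gy$ and $y\mapsto-\int_B\psi y$ respectively.

\begin{lemma}\label{lemKR}{\rm(\cite{KR}; see \cite[Section 4.2]{LR})}
Let $\mathcal A(t,\cdot):X\to X^*$ be progressively measurable and hemicontinuous. Suppose that
\begin{gather*}
\langle\mathcal A(t,y)-\mathcal A(t,y'),y-y'\rangle\le0,\qquad \langle\mathcal A(t,y),y\rangle\le-c\|y\|_X^p+b(t),\\
\|\mathcal A(t,y)\|_{X^*}^{p'}\le C\|y\|_X^p+b(t).
\end{gather*}
Let $b\ge0$ and the $H$-valued $g_k$ be progressively measurable, with $\mathbb E\int_{t_1}^{t_2}(b+\sum_k\|g_k\|_H^2)\dd t<\infty$. Then
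\[
\mathrm dw=\mathcal A(t,w)\dd t+\sum_kg_k\dd W^k,\qquad w(t_1)=0,
\]
has a unique adapted solution with paths in $C([t_1,t_2];H)\cap L^p(t_1,t_2;X)$. It satisfies
\[
\mathrm d\|w\|_H^2=\Big(2\langle\mathcal A(t,w),w\rangle+\sum_k\|g_k\|_H^2\Big)\dd t+2\sum_k(w,g_k)_H\dd W^k .
\]
\end{lemma}

By stopping and uniqueness, it suffices that $\int_{t_1}^{t_2}(b+\sum_k\|g_k\|_H^2)\dd t$ be finite almost surely.

The size of our noise depends on $u$, so we need an inequality that is normalized by the random quadratic variation. Inequalities of this kind are familiar from the theory of self-normalized processes \cite{PKL}.

\begin{lemma}\label{lemexp}
Let $R,N,A,M$ be continuous adapted processes on $[t_1,t_2]$ that vanish at $t_1$. Suppose that $R\ge0$, that $N$ and $A$ are nondecreasing, that $M$ is a local martingale, and that
\[
R=N-A+2M,\qquad \mathrm d[M]\le R\dd N .
\]
For $a>0$ put $Y=\frac{R}{4(a+N)}-\frac14\log\big(1+\frac Na\big)$. Then $\mathbb Ee^{Y(t_2)}\le1$.
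\end{lemma}

\begin{proof}
Let $h=\frac1{4(a+N)}$, so that $\mathrm dh=-4h^2\dd N$. Then $\mathrm dY=-4h^2R\dd N-h\dd A+2h\dd M$. It\^o's formula gives
\[
\mathrm de^Y=e^Y\big(-4h^2R\dd N-h\dd A+2h^2\dd[M]\big)+2he^Y\dd M .
\]
The bracket is nonpositive. Hence $e^Y$ is a nonnegative local supermartingale starting from $1$, and Fatou's lemma finishes the proof.
\end{proof}

\section{H\"older estimates for the homogeneous problem}\label{section3}

Everything in this section is deterministic.

\subsection{Local boundedness of distributional solutions}

For $n\ge1$ let $\phi_n(s)=m\int_0^s(\tau^2+n^{-2})^{\frac{m-1}2}\dd\tau$. These functions are smooth, and $\phi_n'\ge\phi'$.

\begin{lemma}\label{lemapprox}
Let $v$ solve \eqref{hom} in $Q_1$. There are smooth solutions $v_n$ of $\partial_tv_n=\Delta\phi_n(v_n)$ in $Q_{3/4}$ that converge to $v$ in $L^p(Q_{3/4})$.
\end{lemma}

\begin{proof}
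Take $\chi\in C_c^\infty(Q_1)$ with $\chi=1$ on $Q_{7/8}$, and put $y=\chi v$. Then $\partial_ty=\Delta\phi(y)+h$, where
\[
h=\Delta\big(\chi\phi(v)-\phi(y)\big)-2\operatorname{div}\big(\phi(v)D\chi\big)+\phi(v)\Delta\chi+v\,\partial_t\chi .
\]
So $h$ is a sum of spatial derivatives, of order at most two, of functions in $L^{p'}$ that have compact support in $Q_1$ and vanish on $Q_{7/8}$. We use the triple $X\subset H\subset X^*$ on $B_1$. Since $G$ maps $L^p$ into $W^{2,p}$, we have $h\in L^{p'}(-1,1;X^*)$, and the equation for $y$ holds in this space. Mollification gives $h_n\in C_c^\infty(Q_1)$ that vanish on $Q_{3/4}$ and converge to $h$ in the same space.

Let $v_n$ be the classical solution of $\partial_tv_n=\Delta\phi_n(v_n)+h_n$ in $Q_1$ with zero initial and lateral values \cite[Chapter V]{LSU}. The function $y$ vanishes near $t=-1$. Differentiating $\|v_n-y\|_H^2$ in time, we get
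\begin{multline*}
\int_{Q_1}(\phi_n(v_n)-\phi_n(y))(v_n-y)\dd x\dd t\\
\le\Big(\|h_n-h\|_{L^{p'}(-1,1;X^*)}+\|\phi_n(y)-\phi(y)\|_{L^{p'}(Q_1)}\Big)\|v_n-y\|_{L^p(Q_1)} .
\end{multline*}
The left side is at least $c\|v_n-y\|_{L^p(Q_1)}^p$, by $\phi_n'\ge\phi'$ and \eqref{alg}. The bracket on the right tends to zero. Hence $v_n\to y$ in $L^p(Q_1)$.
\end{proof}

\begin{lemma}\label{lembdd}
In the setting of Lemma \ref{lemapprox}, let $\|v\|_{L^p(Q_1)}\le L$. For large $n$ and every $Q'\Subset Q_{1/2}$,
\[
\sup_{Q_{1/2}}|v_n|\le C(d,m,L),\qquad \int_{Q'}\phi_n'(v_n)|Dv_n|^2\dd x\dd t\le C(d,m,L,Q').
\]
Consequently $|v|\le C(d,m,L)$ in $Q_{1/2}$, and $DV(v)\in L^2_{\rm loc}(Q_{1/2})$.
\end{lemma}

\begin{proof}
For $k\ge1$ put
\[
k_j=k(2-2^{-j}),\qquad \rho_j=\tfrac12+2^{-j-2},\qquad Y_j=\int_{Q_{\rho_j}}(v_n-k_j)_+^p\dd x\dd t .
\]
Let $h=\big(v_n-\frac12(k_j+k_{j+1})\big)_+$. Where $h>0$ we have $1\le v_n\le2^{j+3}(v_n-k_j)$, and $\phi_n'(v_n)$ is comparable to $v_n^{m-1}$. Test the equation with $h\zeta^2$, where $\zeta$ is a cutoff between $Q_{\rho_{j+1}}$ and $Q_{\rho_j}$. This gives
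\[
\sup_{|t|<\rho_{j+1}^2}\int_{B_{\rho_{j+1}}}h^2\dd x+\int_{Q_{\rho_{j+1}}}\big(|Dh^{p/2}|^2+h^p\big)\dd x\dd t\le Cb^jY_j,
\]
where $b>1$ depends only on $d$ and $m$ and may grow from line to line. Put $\nu=\max\{d,3\}$. On each time slice, the inequalities of H\"older and Sobolev give
\[
\int h^{p+4/\nu}\dd x\le C\|h^{p/2}\|_{W^{1,2}}^2\Big(\int h^2\dd x\Big)^{2/\nu}.
\]
Therefore
\[
Y_{j+1}\le\big(2^{-j-2}k\big)^{-4/\nu}\int_{Q_{\rho_{j+1}}}h^{p+4/\nu}\dd x\dd t\le Cb^jk^{-4/\nu}Y_j^{1+2/\nu}.
\]
For large $n$ we have $Y_0\le(L+1)^p$. By Lemma \ref{lemiter}, $Y_j\to0$ for a suitable $k=k(d,m,L)$, and so $v_n\le2k$ in $Q_{1/2}$. The same argument applies to $-v_n$.

Testing with $v_n\zeta^2$, where $\zeta\in C_c^\infty(Q_{1/2})$, now gives the gradient bound. Since $|DV(v_n)|^2\le C\phi_n'(v_n)|Dv_n|^2$, the statements about $v$ follow as $n\to\infty$.
\end{proof}

\subsection{Local H\"older regularity and decay}

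In one dimension we use an integral form of the gradient estimate that goes back to Aronson \cite{Ar}. The passage from space to time regularity follows Kruzhkov and Gilding \cite{Gi}.

\begin{proof}[Proof of Theorem \ref{thmhom}]
Lemmas \ref{lembdd} and \ref{lemDF} and the scaling \eqref{scal} show that solutions are locally bounded and continuous. They also show that $\alpha<\frac1m$ is admissible if $\alpha\le\kappa$ and $\beta(\alpha)\le\kappa/2$. Hence $\alpha_0>0$.

Let $d=1$ and $|v|\le1$ in $Q_1$, and take $v_n$ from Lemma \ref{lemapprox}. Put $\psi=\phi_n(v_n)$, $a=\phi_n'(v_n)$ and $y=\psi_x$. Then
\[
\partial_tv_n=y_x,\qquad \partial_ty=(ay_x)_x .
\]
In $Q_{1/2}$ we have $|v_n|+a\le C$ and $\psi^2\le v_n^2a^2\le Ca$. By Lemma \ref{lembdd}, $y$ is bounded in $L^2_{\rm loc}(Q_{1/2})$ uniformly in $n$.

Let $q\ge2$ be even and $\zeta\in C_c^\infty(Q_{1/2})$. Testing the equation for $y$ with $y^{q-1}\zeta^2$ gives
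\begin{equation}\label{flux1}
\sup_t\int y^q\zeta^2\dd x+\iint ay^{q-2}y_x^2\zeta^2\dd x\dd t\le C(q,\zeta)\iint_{\operatorname{supp}\zeta}y^q\dd x\dd t .
\end{equation}
Writing $y^{q+2}=y^{q+1}\psi_x$ and integrating by parts, we also get
\[
\int y^{q+2}\zeta^2\dd x=-\int\psi\big((q+1)y^qy_x\zeta^2+2y^{q+1}\zeta\zeta_x\big)\dd x .
\]
Young's inequality and $\psi^2\le Ca$ turn this into
\begin{equation}\label{flux2}
\int y^{q+2}\zeta^2\dd x\le C(q)\int\big(ay^{q-2}y_x^2\zeta^2+y^q\zeta_x^2\big)\dd x .
\end{equation}
By \eqref{flux1}, \eqref{flux2} and induction, $\|y(t)\|_{L^q(B_{1/3})}\le C(q)$ for $|t|\le\frac19$ and every even $q$.

Thus $\psi$ is H\"older continuous in $x$ of order $1-\frac1q$. Since $|\phi_n(s)-\phi_n(s')|\ge c|s-s'|^m$, the function $v_n$ is H\"older continuous in $x$ of order $\alpha=\frac1m(1-\frac1q)$. Both bounds are uniform in $n$. Now test $\partial_tv_n=y_x$ with a mollifier of radius $\rho\le\frac1{12}$ centred at $x$. For $(t,x),(t',x)\in Q_{1/4}$ we obtain
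\[
|v_n(t,x)-v_n(t',x)|\le C\rho^\alpha+C|t-t'|\rho^{-1-1/q}=C\rho^\alpha+C|t-t'|\rho^{\alpha m-2}.
\]
Choose $\rho=\frac1{12}|t-t'|^{1/(2-\alpha(m-1))}$ and let $n\to\infty$. This proves \eqref{adm}. As $q$ is arbitrary, $\alpha_0=\frac1m$.
\end{proof}

The iteration in the next section uses the following two forms of regularity.

\begin{lemma}\label{lemdecay}
Let $v$ solve \eqref{hom} in $Q_{1/4}$.
\begin{itemize}
\item[\rm(i)] Let $0<\alpha<\alpha_0$ and $E(V(v);Q_{1/4})\le L_0$. There is $L=L(d,m,\alpha,L_0)\ge1$ such that, in $Q_{1/16}$,
\[
|v|\le L,\qquad |v(t,x)-v(t',x')|\le L\big(|x-x'|^\alpha+|t-t'|^{\beta(\alpha)}\big).
\]
\item[\rm(ii)] There are $\delta_0,C_0>0$, depending only on $d$ and $m$, with the following property. If $\frac12\le|\ell|\le2$ and $e:=E(V(v)-\ell;Q_{1/4})\le\delta_0$, then
\[
|V(v)-V(v(0))|\le C_0\rho\,e\quad\text{in }Q_\rho,\quad\text{for all }\rho\le\tfrac1{64}.
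\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) Lemma \ref{lembdd} gives $|v|\le L_1$ in $Q_{1/8}$ for some $L_1\ge1$. For each $z\in Q_{1/16}$, rescale $Q_{1/16}^{L_1}(z)\subset Q_{1/8}$ by \eqref{scal} and apply \eqref{adm}. This handles pairs of nearby points. The bound $|v|\le L_1$ handles the other pairs.

(ii) We take $\delta_0\le1$. By (i), $V(v)$ has a modulus of continuity in $Q_{1/16}$ that depends only on $d$ and $m$. So if $\delta_0$ is small, then $|V(v)-\ell|\le\frac14$ in $Q_{1/16}$. On this range $V$ is bi-Lipschitz. Hence $y=v-V^{-1}(\ell)$ is a weak solution of $\partial_ty=\operatorname{div}(\phi'(v)Dy)$ in $Q_{1/16}$, and $\|y\|_{L^2(Q_{1/16})}\le Ce$. The coefficient $\phi'(v)$ is bounded away from zero and has a controlled H\"older norm. Lemma \ref{lemSch} gives the claim.
\end{proof}

\section{Excess decay estimate}\label{section4}

The cylinders used in the iteration depend on the path, both in position and in shape. We therefore prove the comparison estimate on all cylinders at once.

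\begin{lemma}\label{lemcomp}
Let $u$ be a solution of \eqref{eq} satisfying \eqref{hyp}. There is a random variable $Z\ge0$ with $\mathbb Ee^Z\le C(d,\Omega_T)$ such that the following holds almost surely. Let $Q=Q_r^\lambda(z_0)\subset\Omega_T$ be any cylinder with $r\le1$ and $s:=\lambda^{1-m}r^2\le1$, and put $F=\fint_Q|u|^p$. Then there is a solution $v$ of \eqref{hom} in $Q_{r/4}^\lambda(z_0)$ with
\begin{equation}\label{comp}
E\big(V(u)-V(v);Q_{r/4}^\lambda(z_0)\big)^2\le C(1+K)^2(1+F)\,r^{2\theta}\Big(Z+\log\frac{(2+K)(2+F)}{rs}\Big),
\end{equation}
where $C=C(d,m)$.
\end{lemma}

\begin{proof}
\emph{Step 1: a fixed cylinder.} Let $P=(t_1,t_2)\times B\subset\Omega_T$ be deterministic, where $B$ has radius $\rho\le1$. In the triple $X\subset H\subset X^*$ on $B$, consider
\begin{equation}\label{weq}
\mathrm dw=\big(\Delta(\phi(u)-\phi(u-w))+f\big)\dd t+\sum_kg_k\dd W^k,\qquad w(t_1)=0 .
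\end{equation}
The drift is hemicontinuous, and it is monotone because $\phi$ is increasing. By \eqref{alg},
\begin{equation}\label{coer}
(\phi(u)-\phi(u-w))\,w\ge c\,|w|^p .
\end{equation}
So Lemma \ref{lemKR} applies with $b=C(\|u\|_{L^p(B)}^p+\|f\|_{L^{p'}(B)}^{p'})$, and it provides a solution $w$.

Put $v=u-w$. Pairing \eqref{weq} with $-\Delta\eta$, where $\eta\in C_c^\infty(P)$, shows that $w$ satisfies \eqref{weak} with $\phi(u)-\phi(v)$ in place of $\phi(u)$. When we subtract this identity from \eqref{weak}, the noise and $f$ cancel. Letting $\eta$ run through a countable dense set, we see that almost surely $v$ solves \eqref{hom} in $P$.

By \eqref{coer} and Young's inequality,
\begin{equation}\label{drift}
2\int_Bf\,Gw\dd x\le\int_B(\phi(u)-\phi(v))w\dd x+C_1\rho^{2p'}\int_B|f|^{p'}\dd x .
\end{equation}
Define
\begin{align*}
R(t)&=\|w(t)\|_H^2+\int_{t_1}^t\!\int_B(\phi(u)-\phi(v))(u-v)\dd x\dd\tau,\\
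N(t)&=\int_{t_1}^t\Big(\sum_k\|g_k\|_H^2+C_1\rho^{2p'}\int_B|f|^{p'}\dd x\Big)\dd\tau,\\
M(t)&=\sum_k\int_{t_1}^t(w,g_k)_H\dd W^k .
\end{align*}
It\^o's formula and \eqref{drift} give $R=N-A+2M$ with $A$ nondecreasing. Moreover,
\[
\mathrm d[M]\le\|w\|_H^2\sum_k\|g_k\|_H^2\dd t\le R\dd N .
\]
Apply Lemma \ref{lemexp} with $a=\rho^{2\theta}|P|$, and write $Y_P=Y(t_2)$. Then $\mathbb Ee^{Y_P}\le1$. By \eqref{alg},
\begin{equation}\label{comp1}
c\int_P|V(u)-V(v)|^2\dd x\dd t\le R(t_2)=4(a+N(t_2))\Big(Y_P+\tfrac14\log\Big(1+\frac{N(t_2)}a\Big)\Big).
\end{equation}
Since $\theta\le1<p'<2$, assumption \eqref{hyp} gives
\begin{equation}\label{comp2}
N(t_2)\le C(1+K)^2\,a\Big(1+\fint_P|u|^p\dd x\dd t\Big).
\end{equation}

\emph{Step 2: all cylinders.} Let $\mathcal D$ be the countable family of cylinders $(t-\tau,t+\tau)\times B_\rho(x)\subset\Omega_T$ with
\[
\rho=2^{-i},\quad\tau=2^{-j}\quad(i,j\ge1),\qquad x\in\tfrac{\rho}{4d}\mathbb Z^d,\qquad t\in\tfrac\tau4\mathbb Z .
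\]
For given $(i,j)$ there are at most $C2^{di+j}$ of them, and each has measure $C2^{-di-j}$. Hence $\sum_{P\in\mathcal D}|P|^2<\infty$. The random variable
\[
Z=\log\Big(1+\sum_{P\in\mathcal D}|P|^2e^{Y_P}\Big)
\]
therefore satisfies $\mathbb Ee^Z\le C(d,\Omega_T)$. By its definition, $Y_P\le Z+2\log\frac1{|P|}$ for every $P\in\mathcal D$.

Given $Q$, take dyadic $\rho\in[\frac r3,\frac{2r}3)$ and $\tau\in[\frac s3,\frac{2s}3)$, and the admissible centre nearest to $z_0$. This centre is within $\rho/8$ of $x_0$ and within $\tau/8$ of $t_0$. The resulting $P\in\mathcal D$ satisfies $Q_{r/4}^\lambda(z_0)\subset P\subset Q$, and these three sets have comparable measures. Now \eqref{comp} follows from \eqref{comp1} and \eqref{comp2}.
\end{proof}

The next lemma is deterministic. As long as $u$ is small, the cylinders are adapted to its size. Once $u$ is close to a nonzero constant, their shape is frozen and a linear iteration takes over. An alternative of this kind is used for the gradient in \cite{DF} and, with measure data, in \cite{KM}.

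\begin{lemma}\label{lemexcess}
Let $0<\alpha<\alpha_0$ and $\gamma=\frac p2\alpha$. There are $\Lambda,C\ge1$ and $\varepsilon\in(0,1)$, depending only on $d,m,\alpha$, with the following property. Let $u\in L^p(Q_1)$ satisfy $E(V(u);Q_1)\le1$ and the condition
\begin{itemize}
\item[\rm(A)] if $0<r\le1$, $r^\alpha\le\lambda\le\Lambda$ and $E(V(u);Q_r^\lambda)\le\Lambda^{p/2}$, then there is a solution $v$ of \eqref{hom} in $Q_{r/4}^\lambda$ with $E(V(u)-V(v);Q_{r/4}^\lambda)\le\varepsilon r^\gamma$.
\end{itemize}
Then there is a number $u_*$ with $|u_*|\le C$ such that, for all $r\in(0,1]$,
\begin{equation}\label{excess}
E\big(V(u)-V(u_*);Q_r^{\lambda(r)}\big)\le Cr^\gamma,\qquad\text{where }\lambda(r)=\max\{r^\alpha,|u_*|\}.
\end{equation}
\end{lemma}

\begin{proof}
Write $U=V(u)$, $\omega=2-\alpha(m-1)$ and $C_1=4^{(d+2)/2}+1$. Since $\alpha<\frac1m$, we have $\omega>1$ and $\gamma<1$. The cylinders in (A) lie in $Q_1$, because $\lambda^{1-m}r^2\le r^\omega$. Fix $\alpha'\in(\alpha,\alpha_0)$. Let $L$ be given by Lemma \ref{lemdecay}(i) for $\alpha'$ and $L_0=C_1$, and put $\Lambda=2L$.

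\emph{Step 1: the nondegenerate regime.} We claim that there is $\delta>0$ such that the following holds for small $\varepsilon$. Suppose that $s\le1$ and
\begin{equation}\label{nondeg}
s^\alpha\le\lambda\le L,\qquad|\ell_0|=\lambda^{p/2},\qquad E(U-\ell_0;Q_s^\lambda)\le\delta\lambda^{p/2}.
\end{equation}
Then there is $\ell_\infty$ with
\begin{equation}\label{nondeg2}
|\ell_\infty-\ell_0|\le\tfrac12|\ell_0|,\qquad E(U-\ell_\infty;Q_r^\lambda)\le C\lambda^{p/2}(r/s)^\gamma\quad\text{for }r\le s .
\end{equation}

Choose $\rho_1\le\frac1{64}$ with $C_0C_1\rho_1\le\frac12\rho_1^\gamma$, which is possible since $\gamma<1$. Put $D=\rho_1^{-(d+2)/2}$. Then choose $\delta\le\frac12$ and $\varepsilon\le\delta$ so that
\[
C_1\delta\le\delta_0,\qquad\frac{(1+D)\delta}{1-\rho_1^\gamma}\le\frac12,\qquad\frac{D\varepsilon}\delta\le\frac12\rho_1^\gamma .
\]
Let $r_k=s\rho_1^k$ and $e_k=\delta\lambda^{p/2}\rho_1^{k\gamma}$. We construct numbers $\ell_k$ with
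\[
E(U-\ell_k;Q_{r_k}^\lambda)\le e_k,\qquad|\ell_k-\ell_0|\le\tfrac12|\ell_0| .
\]
Suppose that $\ell_0,\dots,\ell_k$ have been found. Then $E(U;Q_{r_k}^\lambda)\le2\lambda^{p/2}\le\Lambda^{p/2}$, so (A) provides $v$ in $Q_{r_k/4}^\lambda$. Since $s^\gamma\le\lambda^{p/2}$, the error in (A) is at most $\frac\varepsilon\delta e_k$. Thus
\[
E(V(v)-\ell_k;Q_{r_k/4}^\lambda)\le C_1e_k\le\delta_0\lambda^{p/2}.
\]
After the scaling \eqref{scal}, Lemma \ref{lemdecay}(ii) applies. With $\ell_{k+1}=V(v(0))$ it gives
\[
E(U-\ell_{k+1};Q_{r_{k+1}}^\lambda)\le C_0C_1\rho_1e_k+\frac{D\varepsilon}\delta e_k\le e_{k+1}.
\]
It follows that $|\ell_{k+1}-\ell_k|\le e_{k+1}+De_k\le(1+D)e_k$. Summing these bounds gives $|\ell_{k+1}-\ell_0|\le\frac12|\ell_0|$, and the induction continues. The limit $\ell_\infty$ satisfies $|\ell_\infty-\ell_k|\le Ce_k$, which proves \eqref{nondeg2}.

\emph{Step 2: an alternative.} Let $v$ be given by (A) with $r=\lambda=1$. Then $E(V(v);Q_{1/4})\le C_1$, so Lemma \ref{lemdecay}(i) applies. Fix $\rho\le\frac1{256}$ with $2L\rho^{\alpha'}\le\frac14\rho^\alpha$. The cylinder $Q_\rho^{\rho^\alpha}=(-\rho^\omega,\rho^\omega)\times B_\rho$ lies in $Q_{1/16}$. Since $\omega\beta(\alpha')\ge\alpha'$, on this cylinder
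\[
|v-v(0)|\le2L\rho^{\alpha'}\le\tfrac14\rho^\alpha .
\]

Suppose first that $|v(0)|\le\frac14\rho^\alpha$. Then $|V(v)|\le\frac12\rho^\gamma$ there. If $\varepsilon$ is small, we get
\begin{equation}\label{deg}
E\big(U;Q_\rho^{\rho^\alpha}\big)\le\tfrac12\rho^\gamma+C(\rho)\varepsilon\le\rho^\gamma .
\end{equation}

Otherwise $\lambda:=|v(0)|$ lies in $[\frac14\rho^\alpha,L]$. Put $\ell_0=V(v(0))$. By Lemma \ref{lemdecay}(i) there is $s=s(d,m,\alpha)>0$ such that $s^\alpha\le\frac14\rho^\alpha$, $Q_s^\lambda\subset Q_{1/16}$, and $|V(v)-\ell_0|\le\frac12\delta\lambda^{p/2}$ on $Q_s^\lambda$. Then
\[
E(U-\ell_0;Q_s^\lambda)\le\tfrac12\delta\lambda^{p/2}+C(s)\varepsilon .
\]
So \eqref{nondeg} holds once $\varepsilon$ is small enough. This fixes $\varepsilon$.

\emph{Step 3: iteration.} If \eqref{deg} holds, then $\rho^{-\alpha}u(\rho^\omega t,\rho x)$ satisfies the hypotheses of the lemma again. Indeed, a cylinder with parameters $(r,\lambda)$ for the new function is a cylinder with parameters $(\rho r,\rho^\alpha\lambda)$ for $u$, and the error bound $\varepsilon r^\gamma$ is preserved. We repeat Step 2 for as long as its first case occurs.

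If the first case always occurs, then
\begin{equation}\label{degi}
E\big(U;Q_{\rho^i}^{\rho^{i\alpha}}\big)\le\rho^{i\gamma}
\end{equation}
for all $i\ge0$, and \eqref{excess} holds with $u_*=0$.

Otherwise the second case occurs for the first time after $j\ge0$ rescalings, and \eqref{degi} holds for $i\le j$. Define $u_*$ by $V(u_*)=\rho^{j\gamma}\ell_\infty$. Then $|u_*|$ is comparable to $\rho^{j\alpha}\lambda$, and hence to $\rho^{j\alpha}$. There are two ranges of $r$, separated by $c\rho^j$ for a small $c=c(d,m,\alpha)$.

If $r\le c\rho^j$, then $\lambda(r)=|u_*|$, and $Q_r^{\lambda(r)}$ lies in $Q_{Cr}^{\rho^{j\alpha}\lambda}$ with comparable measure. So \eqref{excess} follows from \eqref{nondeg2}.

If $r>c\rho^j$, let $i\le j$ be the largest index with $\rho^i\ge r$. Then $\rho^i\le Cr$, $|V(u_*)|\le Cr^\gamma$, and $r^\alpha\le\lambda(r)\le Cr^\alpha$. Hence $Q_r^{\lambda(r)}$ lies in $Q_{\rho^i}^{\rho^{i\alpha}}$ with comparable measure, and \eqref{excess} follows from \eqref{degi}.
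\end{proof}

\section{H\"older estimates for the stochastic problem}\label{section5}

\subsection{Oscillation estimate}

\begin{proof}[Proof of Theorem \ref{thmmain}]
Fix a path for which Lemma \ref{lemcomp} holds and $S<\infty$. Let $\alpha=2\gamma/p<\alpha_0$, and take $\Lambda$ and $\varepsilon$ from Lemma \ref{lemexcess}. Choose an open set $\mathcal O$ with $\mathcal K\subset\mathcal O\Subset\Omega_T$.

\emph{Step 1: the initial scale.} Put
\[
r_0=c_0S^{-3/\theta},\qquad\lambda_0=\big(1+|B_1|^{-1/2}\big)S^{p/2}r_0^{-(d+2)/2}\ge1 .
\]
Here $c_0\in(0,1)$ is deterministic, and so small that $Q_{r_0}(z)\subset\Omega_T$ for all $z\in\mathcal O$. For such $z$,
\[
\fint_{Q_{r_0}^{\lambda_0}(z)}|u|^p\dd x\dd t\le\frac{\lambda_0^{m-1}S^p}{2|B_1|r_0^{d+2}}\le\lambda_0^p .
\]
Let $\tilde u$ be obtained from $u$ by the scaling \eqref{scal} on $Q_{r_0}^{\lambda_0}(z)$. Then $E(V(\tilde u);Q_1)\le1$.

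We check (A) for $\tilde u$. A cylinder $Q_r^\lambda$ as in (A) corresponds to $Q_{rr_0}^{\lambda\lambda_0}(z)$ for $u$. On the latter,
\[
F\le(\Lambda\lambda_0)^p,\qquad(\Lambda\lambda_0)^{1-m}(rr_0)^2\le s\le1 .
\]
By the definition of $\lambda_0$, the logarithm in \eqref{comp} is at most $C\log\frac S{rr_0}$. We divide \eqref{comp} by $\lambda_0^p$ and use $\gamma<\theta$. The rescaled comparison function $\tilde v$ satisfies
\begin{align*}
E\big(V(\tilde u)-V(\tilde v);Q_{r/4}^\lambda\big)^2&\le CS^2(rr_0)^{2\theta}\Big(S+\log\frac S{rr_0}\Big)\\
&\le CS^3(rr_0)^{\theta+\gamma}\le Cc_0^\theta\,r^{2\gamma},
\end{align*}
where $C$ does not depend on $c_0$. If $c_0$ is small, this is at most $\varepsilon^2r^{2\gamma}$, and (A) holds.

The numbers $r_0$ and $\lambda_0$ do not depend on $z$. We may therefore rescale once and for all, keeping the names $u$ and $\mathcal O$. Lemma \ref{lemexcess} gives, for each $z\in\mathcal O$, a number $u_*(z)$ with $|u_*(z)|\le C$ and
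\begin{equation}\label{camp}
E\big(V(u)-V(u_*(z));Q_r^{\lambda(r,z)}(z)\big)\le Cr^\gamma\quad\text{for }r\le1,
\end{equation}
where $\lambda(r,z)=\max\{r^\alpha,|u_*(z)|\}$.

As $r\to0$, these cylinders have the standard parabolic shape if $u_*(z)\ne0$. If $u_*(z)=0$, their half-length in time is $r^{2-\alpha(m-1)}$. Each of the two families is comparable to the balls of a metric for which Lebesgue measure is doubling. The differentiation theorem thus holds for both, and $u_*=u$ a.e.\ in $\mathcal O$.

\emph{Step 2: two points.} Let $z_1\ne z_2$ be points of $\mathcal O$. Put $\lambda_i=|u_*(z_i)|$ and $U_i=V(u_*(z_i))$. We may assume that $\lambda_1\ge\lambda_2$ and $\lambda_1>0$. Let
\[
r^2=|x_1-x_2|^2+\lambda_1^{m-1}|t_1-t_2| .
\]
We claim that
\begin{equation}\label{two}
|U_1-U_2|\le Cr^\gamma .
\end{equation}
This is clear if $r\ge\frac12$ or $\lambda_1\le(2r)^\alpha$, because $|U_1-U_2|\le2\lambda_1^{p/2}$ and $\lambda_1\le C$.

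In the remaining case $\lambda(2r,z_1)=\lambda_1$, and $\lambda:=\lambda(r,z_2)\le\lambda_1$. The cylinder $Q_r^{\lambda_1}(z_2)$ lies both in $Q_{2r}^{\lambda_1}(z_1)$ and in $Q_r^\lambda(z_2)$. Averaging over it and using \eqref{camp} at both points, we get
\[
|U_1-U_2|^2\le C(\lambda_1/\lambda)^{m-1}r^{2\gamma}.
\]
If $\lambda_2\ge\frac12\lambda_1$, this is \eqref{two}. If $\lambda_2<\frac12\lambda_1$, the left side is at least $c\lambda_1^{m+1}$. Since $\lambda\ge r^\alpha$, we then find
\[
\lambda_1^2\le Cr^{2\gamma-\alpha(m-1)}=Cr^{2\alpha}.
\]
So $|U_1-U_2|\le2\lambda_1^{p/2}\le Cr^\gamma$, and \eqref{two} holds in this case too.

\emph{Step 3: conclusion.} By \eqref{two}, $u_*$ is continuous in $\mathcal O$. Exhausting $\Omega_T$, we obtain the continuous representative. In the original variables $|u|\le C\lambda_0$ on $\mathcal K$, and \eqref{two} becomes \eqref{main1} with the constant $C\lambda_0^{p/2}r_0^{-\gamma}$. Both constants are at most $CS^n$.

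It remains to deduce \eqref{main2}. Put $h=|u(z)-u(z')|$ and $\lambda=\max\{|u(z)|,|u(z')|\}\ge h/2$. By \eqref{alg} and \eqref{main1}, at least one of the inequalities
\[
\lambda^{\frac{m-1}2}h\le CS^n|x-x'|^\gamma,\qquad\lambda^{\frac{(1-\gamma)(m-1)}2}h\le CS^n|t-t'|^{\gamma/2}
\]
holds. The first gives $h\le CS^n|x-x'|^\alpha$. The second gives $h\le CS^n|t-t'|^{\beta(\alpha)}$, because $\frac{\gamma}{2+(1-\gamma)(m-1)}=\beta(\alpha)$.
\end{proof}

For Corollary \ref{corwhite} we may take any $\gamma<\frac12$, and $\beta(\frac1{m+1})=\frac1{m+3}$.

\subsection{Optimality of the exponents}

\begin{proof}[Proof of Theorem \ref{thmopt}]
Put $\omega=2-\alpha_*(m-1)$, so that $\omega\beta_*=\alpha_*$ and $\omega+2\theta-2=2\alpha_*$. Fix a nonzero $\eta\in C_c^\infty(B_1)$ with $\int\eta\dd x=0$, and a rational $\kappa>0$. For $r=2^{-i}$ let
\[
\tau=r^{\omega+\kappa},\qquad\eta_{r,y}(x)=r^{-d}\eta\Big(\frac{x-y}r\Big).
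\]
For $y\in r\mathbb Z^d$ and $t\in\tau\mathbb Z$ with $[t,t+\tau]\times\overline{B_r(y)}\subset\Omega_T$, define
\[
J(r,t,y)=\sum_k\langle g_k,\eta_{r,y}\rangle\big(W^k(t+\tau)-W^k(t)\big).
\]
This is a centred Gaussian variable with variance $c_\eta\tau r^{2\theta-2}=c_\eta r^{2\alpha_*+\kappa}$, where $c_\eta>0$. Hence
\[
\mathbb P\big(|J(r,t,y)|\le r^{\alpha_*+5\kappa/8}\big)\le Cr^{\kappa/8}.
\]
For fixed $r$ and $y$, the variables with different $t$ are independent. There are at most $Cr^{-d-\omega-\kappa}$ pairs $(t,y)$. Fix an integer $q$ with $q\kappa/8>d+\omega+\kappa$. By the Borel--Cantelli lemma, almost surely the following holds for all small $r$ and all $y$: among any $q$ consecutive values of $t$ there is one with
\begin{equation}\label{big}
|J(r,t,y)|>r^{\alpha_*+5\kappa/8}.
\end{equation}
Since $u$ is continuous, \eqref{weak} also gives, almost surely for all these $(r,t,y)$,
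\begin{equation}\label{incr}
\int\big(u(t+\tau,x)-u(t,x)\big)\eta_{r,y}\dd x=\int_t^{t+\tau}\!\!\int\phi(u)\Delta\eta_{r,y}\dd x\dd t'+J(r,t,y).
\end{equation}
We fix a path for which these statements hold for every rational $\kappa>0$, and for which Theorem \ref{thmmain} holds. From now on the constants may depend on the path.

Let $u(z_0)=0$. Choose $\kappa$ with $\alpha_*+\kappa<\min\{\alpha_1,\omega\beta_1\}$. Then choose $\alpha\in(0,\alpha_*)$ with $m(\alpha_*-\alpha)\le\kappa/4$. For each small $r$ we can pick $(t,y)$ satisfying \eqref{big}, with $|y-x_0|\le\sqrt d\,r$ and $|t-t_0|\le q\tau$.

Since $\alpha_*\le\alpha_0$, estimate \eqref{main2} holds with the exponent $\alpha$. Also $\tau^{\beta(\alpha)}\le r^\alpha$, because $\omega+\kappa\ge2-\alpha(m-1)$. Therefore $|u|\le Cr^\alpha$ on $[t,t+\tau]\times B_r(y)$. The double integral in \eqref{incr} is then at most
\[
C\tau r^{m\alpha-2}=Cr^{\alpha_*+\kappa-m(\alpha_*-\alpha)}\le Cr^{\alpha_*+3\kappa/4}
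\]
in absolute value. By \eqref{big}, for all small $r$,
\begin{equation}\label{lower}
\Big|\int\big(u(t+\tau,x)-u(t,x)\big)\eta_{r,y}\dd x\Big|\ge\tfrac12r^{\alpha_*+5\kappa/8}.
\end{equation}

If the first bound in \eqref{toogood} held near $z_0$, the left side of \eqref{lower} would be at most $Cr^{\alpha_1}$, since $\eta$ has mean zero. If the second held, it would be at most $C\tau^{\beta_1}\le Cr^{\omega\beta_1}$. By the choice of $\kappa$, either bound contradicts \eqref{lower} as $r\to0$.
\end{proof}

\end{document}
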